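\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{prop}[sat]{Proposition}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\CK}{\mathcal K}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\FM}{\mathfrak m}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Thu}{Thu}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[]{Counting and distribution of geodesics in the orbits of large subgroups of the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mirzakhani counted the geodesics in an orbit of the mapping class group of a closed surface of genus $g$, and Erlandsson and Souto found their distribution in the unit tangent bundle. We study both problems for subgroups of infinite index whose growth exponent $\delta$ exceeds $6g-7$, with no finiteness assumption. We show that $\delta$ is determined by the bottom of the spectrum of the foliated Laplacian. The counting function is regularly varying, and it is asymptotic to a positive multiple of $L^\delta$ exactly when the bottom of the spectrum is an eigenvalue. As an application, all limit distributions of the geodesics of given type in a non-zero homology class are singular with respect to the Erlandsson--Souto measure.
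\end{abstract}

\maketitle

\section{}

Fix a closed, connected, orientable surface $S$ of genus $g\ge2$ with a metric of negative curvature, and let $\Map(S)$ be its orientation preserving mapping class group. Closed geodesics will be primitive and unoriented, and two of them have the same {\em type} if they lie in the same $\Map(S)$-orbit. A closed geodesic $\gamma$ carries a flow and flip invariant measure $\overline\gamma$ on $T^1S$ whose total mass is its length $\ell_S(\gamma)$. Given a subgroup $\Gamma\subset\Map(S)$ and a closed geodesic $\gamma_0$, we are interested in
$$N(L)=\vert\{\gamma\in\Gamma\gamma_0:\ \ell_S(\gamma)\le L\}\vert\qquad\text{and}\qquad m_L=\sum_{\gamma\in\Gamma\gamma_0,\ \ell_S(\gamma)\le L}\overline\gamma.$$
When $\Gamma$ has finite index, Mirzakhani \cite{M1,M2} proved that $N(L)$ is asymptotic to a positive multiple of $L^{6g-6}$. For the whole group, Erlandsson and Souto \cite{ES} proved that $m_L/\Vert m_L\Vert$ converges to a measure $\FM^S$ which does not depend on $\gamma_0$.

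Subgroups of infinite index appear as soon as one records more about a geodesic than its type, for instance its homology class. The goal of this paper is to count and distribute geodesics for such subgroups. Choose a system $\sigma$ of simple closed geodesics cutting $S$ into disks and set
$$\delta=\delta(\Gamma)=\limsup_{L\to\infty}\frac{\log\vert\{\phi\in\Gamma:\ \ell_S(\phi\sigma)\le L\}\vert}{\log L}.$$
This is also the critical exponent of $\Gamma$ acting on Teichm\"uller space. The group $\SL_2\BR$ acts on the space $\CQ^1$ of marked quadratic differentials of unit area, preserving the Masur--Veech measure. The $\SO_2$-quotients of its orbits are hyperbolic planes, which we normalize to have curvature $-1$. Their Laplacians define the {\em foliated Laplacian} $\Delta\ge0$ on the $\SO_2$-invariant functions in $L^2(\CQ^1/\Gamma)$. Let $\Lambda_0=\Lambda_0(\Gamma)$ be the bottom of its spectrum. Although $\Delta$ only sees two directions, it satisfies an exact analogue of the Elstrodt--Patterson--Sullivan formula \cite{Sullivan}:

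\begin{sat}\label{spectral}
For every subgroup $\Gamma\subset\Map(S)$ we have $\delta>6g-7$ if and only if $\Lambda_0<\frac14$, and in this case
$$\delta=6g-7+\sqrt{1-4\Lambda_0}.$$
\end{sat}

Above this threshold we can count. We assume that $\Gamma$ contains a finite index subgroup of the stabilizer $\Stab(\gamma_0)\subset\Map(S)$. This is no condition at all if $\gamma_0$ is filling.

\begin{sat}\label{counting}
Suppose that $\delta(\Gamma)>6g-7$ and that $\Gamma$ contains a finite index subgroup of $\Stab(\gamma_0)$. Then
$$\lim_{L\to\infty}\frac{N(rL)}{N(L)}=r^\delta\quad\text{for all }r>0.$$
Moreover, $N(L)/L^\delta$ has a finite limit, and this limit is positive if and only if $\Lambda_0$ is an eigenvalue of $\Delta$.
\end{sat}

For Kleinian groups, counting by spectral methods goes back to Lax and Phillips \cite{LP}. For subgroups of $\Map(S)$, Gekhtman \cite{G} and Gekhtman--Ma \cite{GM} counted lattice points in Teichm\"uller space when the Bowen--Margulis measure is finite. Yang \cite{Y} obtained purely exponential growth for statistically convex cocompact subgroups. Theorem \ref{counting} needs no hypothesis of this kind, and $\Gamma$ need not be finitely generated.

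We turn to the distribution. Like a closed geodesic, a measured lamination $\lambda\in\ML$ has an associated measure $\overline\lambda$ on $T^1S$. By \cite{ES}, $\FM^S$ is a multiple of $\int_{\{\ell_S\le1\}}\overline\lambda\,d\FM_{\Thu}(\lambda)$, where $\FM_{\Thu}$ is the Thurston measure.

\begin{sat}\label{distribution}
With the assumptions of Theorem \ref{counting}, every sequence $L\to\infty$ has a subsequence along which
$$\frac{m_L}{\Vert m_L\Vert}\longrightarrow\frac{\delta+1}\delta\int_{\{\ell_S\le1\}}\overline\lambda\,d\mu(\lambda)$$
for a $\Gamma$-invariant Radon measure $\mu$ on $\ML$ which is homogeneous of degree $\delta$. If $\Lambda_0$ is an eigenvalue, then the whole family converges. If $\delta<6g-6$ and $\Gamma$ contains an infinite normal subgroup of $\Map(S)$, then every limit is singular with respect to $\FM^S$.
\end{sat}

The condition $\delta>6g-7$ may look restrictive, but it is automatic in the most natural situations:

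\begin{sat}\label{gap}
If $\Gamma$ contains a finite index subgroup of the stabilizer of a simple closed geodesic $\alpha$, and does not fix $\alpha$, then $\delta(\Gamma)>6g-7$. There are such subgroups for which $\delta$ is arbitrarily close to $6g-7$ and $\Lambda_0$ is an eigenvalue.
\end{sat}

Consider for example any $\Map(S)$-equivariant invariant of the simple closed geodesics of a given type. Its fibers are orbits of subgroups containing a stabilizer. So either the invariant determines the geodesic, or Theorems \ref{counting} and \ref{distribution} apply to its fibers. They also apply to the orbit of a simple closed geodesic $\alpha$ under any infinite normal subgroup $\Gamma'$, because this is an orbit of $\Gamma'\cdot\Stab(\alpha)$.

The basic invariant is the homology class. Rivin \cite{R} asked how many simple closed geodesics of length at most $L$ lie in a given class. Patsankov \cite{P} bounded their number between multiples of $L^{6g-8}$ and $L^{6g-6}$. For the set of all closed geodesics, prescribing the class changes the count only by a power of $L$ \cite{PS} and does not change the distribution \cite{La,Z}. Once the type is fixed, the distribution changes completely:

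\begin{sat}\label{homology}
Let $\gamma_0$ be a closed geodesic with non-zero homology class $\pm x$, and let $\Gamma_x$ be the stabilizer of $\{\pm x\}$. Then $\Gamma_x\gamma_0$ is the set of geodesics of type $\gamma_0$ and class $\pm x$. Its counting function is regularly varying with an exponent $\delta_g\in(6g-7,6g-6)$ which only depends on $g$, and $N(L)/L^{\delta_g}$ converges. Every accumulation point of $m_L/\Vert m_L\Vert$ is singular with respect to $\FM^S$.
\end{sat}

A few words on the proofs. As in Margulis's method, and its version for Teichm\"uller space in \cite{ABEM}, we compare orbit counts with correlations of the Teichm\"uller flow. In infinite volume we have no mixing to work with. We use instead that these correlations are essentially Laplace transforms of spectral measures, which forces their ratios to converge. Geodesic currents, used much as in \cite{book,RS}, then allow us to pass from mapping classes to curves.

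Section \ref{sec2} fixes notation, and Section \ref{sec3} compares counting curves with counting mapping classes. We prove Theorem \ref{spectral} in Section \ref{sec4} and the ratio limit theorem for correlations in Section \ref{sec5}. The remaining four theorems are proved in Sections \ref{sec6} to \ref{sec9}.

\subsection*{Comments}

\subsubsection*{What is left open}
We do not know whether $\Lambda_0(\Gamma_x)$ is an eigenvalue. In Theorem \ref{homology} we therefore cannot say whether the limit of $N(L)/L^{\delta_g}$ is positive, nor whether the accumulation point is unique.

\subsubsection*{Punctures}
We only treat closed surfaces. For the twice-punctured torus, Patsankov \cite{P} obtained the lower bound $L^{3.011\ldots}$ in a homology class by repeatedly cutting along curves. This is a precursor of Theorem \ref{gap}.

\section{}\label{sec2}

From now on $h=6g-6$. The letters $c$ and $C$ denote positive constants which may change from line to line, and $A\asymp B$ means $cB\le A\le CB$.

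We refer to \cite{Bo,book} for the facts in this paragraph. The space $\CC$ of geodesic currents is a locally compact cone containing the closed geodesics. Length extends to a continuous linear function $\ell_S$ on $\CC$, and the intersection number to a continuous $\Map(S)$-invariant bilinear form $\iota$. The map $\gamma\mapsto\overline\gamma$ also extends continuously and linearly. The measured laminations are the currents with $\iota(\xi,\xi)=0$, and the topology of $\ML$ is given by the intersection numbers with simple curves. The function $\Vert\xi\Vert=\iota(\xi,\sigma)$ is proper and vanishes only at $0$. Hence $\Vert\xi\Vert\asymp\ell_S(\xi)$ and $\iota(\xi,\xi')\le C\Vert\xi\Vert\Vert\xi'\Vert$.

For a mapping class $\phi$ we set $|\phi|=\Vert\phi\sigma\Vert=|\phi^{-1}|$, and we write
$$n(L)=\vert\{\phi\in\Gamma:\ |\phi|\le L\}\vert.$$
We have $\Vert\phi\xi\Vert\le C|\phi|\Vert\xi\Vert$ and $|\phi\psi|\le C|\phi||\psi|$. If $T_\alpha$ is the Dehn twist along $\alpha$, the standard estimate for intersection numbers of twisted curves gives
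\begin{equation}\label{twist}
|\phi T_\alpha^j|\le|\phi|+|j|\cdot\Vert\alpha\Vert\cdot\Vert\phi\alpha\Vert.
\end{equation}
Fix a point $o$ in Teichm\"uller space. The square root of extremal length at $o$ is comparable to $\Vert\cdot\Vert$ on $\ML$. Kerckhoff's formula \cite{K} for the Teichm\"uller distance thus yields
\begin{equation}\label{kerckhoff}
|\phi|\asymp e^{d(o,\phi o)}.
\end{equation}

We say that a current $\xi$ {\em fills} if $\iota(\xi,\lambda)>0$ for all $\lambda\in\ML\setminus\{0\}$. This is an open condition.

\begin{lem}\label{proper}
If $\CK$ is a compact set of filling currents, then $\iota(\xi,\lambda)\asymp\Vert\lambda\Vert$ and $\Vert\phi\xi\Vert\asymp|\phi|$ uniformly for $\xi\in\CK$, $\lambda\in\ML$ and $\phi\in\Map(S)$. In particular, $\phi\CK$ meets $\CK$ for only finitely many $\phi$.
\end{lem}
\begin{proof}
The first estimate holds by compactness. Apply it to the components of $\phi^{-1}\sigma$ to get the second.
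\end{proof}

Call $\lambda\in\ML\setminus\{0\}$ {\em generic} if its multiples are the only measured laminations having zero intersection with it. Almost every lamination is generic \cite{Ma1}, and so are the invariant laminations of a pseudo-Anosov map. If $\lambda$ is generic and $\iota(\lambda,\xi)>0$, then $\lambda+\xi$ fills.

Note also that if $\Vert\xi_k\Vert\to\infty$ while $\iota(\xi_k,\xi_k)$ stays bounded, then $\xi_k/\Vert\xi_k\Vert$ accumulates only on $\ML$. If in addition $\iota(\xi_k,\lambda)$ stays bounded for a generic $\lambda$, then $\xi_k$ converges projectively to $\lambda$. In particular, for a pseudo-Anosov map $\psi$ the currents $\psi^k\xi$ converge projectively to the attracting lamination, uniformly on compact sets of currents $\xi$ crossing the repelling one.

\section{}\label{sec3}

In this section we show that $N(L)$ and $n(L)$ have the same order of growth.

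\begin{lem}\label{complete}
Let $\gamma_0$ be a closed geodesic, or a finite ordered collection of distinct ones, and suppose that $\Gamma$ contains a finite index subgroup of $\Stab(\gamma_0)$. Then every $\gamma\in\Gamma\gamma_0$ is of the form $\phi\gamma_0$ with $\phi\in\Gamma$ and $|\phi|\le C\Vert\gamma\Vert$.
\end{lem}
\begin{proof}
It suffices to find $\phi$ in $\Map(S)$, because we can then correct it by one of finitely many elements of $\Stab(\gamma_0)$.

The graph $\gamma\cup\sigma$ cuts $S$ into disks. As long as possible, erase an edge outside $\gamma$ which either separates two distinct faces or has a free end. We are left with a graph $X\supset\gamma$ without free ends. Its faces are disks, one in each component of $S\setminus\gamma$, so their number is bounded in terms of $\gamma_0$. By Euler's formula, $X$ has boundedly many edges once we forget the vertices of valence two. Thus only finitely many pairs $(X,\gamma)$ occur up to orientation preserving homeomorphism.

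For each of them fix a model $(X',\gamma')$ with $\gamma'$ homotopic to $\gamma_0$, and homotope $\sigma$ into $X'$. If $\phi$ maps a model to $(X,\gamma)$, then $\phi\sigma$ is represented by paths which cross each edge of $X$ boundedly often. The total length of $X$ is at most $\ell_S(\gamma)+\ell_S(\sigma)$, and the claim follows.
\end{proof}

\begin{lem}\label{stabilizer}
If $\alpha$ is a simple closed geodesic, then for large $L$ we have
$$\vert\{\phi\in\Stab(\alpha):\ |\phi|\le L\}\vert\asymp L^{h-1}.$$
\end{lem}
\begin{proof}
Take a compact set $U\subset\ML$ of positive measure such that $\alpha+\lambda$ fills for all $\lambda\in U$. By Lemma \ref{proper}, the sets $\phi U$ with $\phi\in\Stab(\alpha)$ have bounded overlap. For $|\phi|\le L$ they lie in $\{\Vert\cdot\Vert\le CL,\ \iota(\alpha,\cdot)\le C\}$. In Dehn--Thurston coordinates one sees that this set has Thurston measure $O(L^{h-1})$. This gives the upper bound.

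For the lower bound, let $\beta_0$ consist of one non-peripheral simple closed geodesic in each component of $S\setminus\alpha$. By Mirzakhani's theorem for these components \cite{M1,book}, at least $cL^{h-2}$ elements $\beta\in\Stab(\alpha)\beta_0$ have length at most $L$. Lemma \ref{complete}, applied to $(\alpha,\beta_0)$, gives $\phi_\beta\in\Stab(\alpha)$ with $\phi_\beta\beta_0=\beta$ and $|\phi_\beta|\le CL$. The elements $\phi_\beta T_\alpha^j$ with $|j|\le L$ are distinct, and by \eqref{twist} they have size at most $CL$.
\end{proof}

A subgroup is {\em non-elementary} if it contains two pseudo-Anosov maps without common invariant lamination. Every other subgroup is virtually cyclic or virtually fixes a simple closed geodesic \cite{Iv,MP}. So Lemma \ref{stabilizer} and \eqref{kerckhoff} show that $\Gamma$ is non-elementary whenever $\delta(\Gamma)>h-1$.

\begin{lem}\label{finitetoone}
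Let $\Gamma$ be non-elementary and let $\gamma_0$ be a closed geodesic. There are $\eta_1,\dots,\eta_k\in\Gamma\gamma_0$ and a partition $\Gamma=\Gamma_1\sqcup\dots\sqcup\Gamma_k$ such that the map $\phi\mapsto\phi\eta_j$ is boundedly finite-to-one on $\Gamma_j$.
\end{lem}
\begin{proof}
Given $\nu\in\ML\setminus\{0\}$, take a pseudo-Anosov map in $\Gamma$ whose attracting lamination is not a multiple of $\nu$. Applying a high power of it to $\gamma_0$, we get $\eta\in\Gamma\gamma_0$ such that $\eta+\nu$ fills. In particular $\iota(\eta,\nu)>0$.

By compactness there are thus $\eta_1,\dots,\eta_k\in\Gamma\gamma_0$ and compact sets $\CK_1,\dots,\CK_k\subset\CC$ with the following properties. The union of the $\CK_j$ is a neighborhood of $\{\nu\in\ML:\Vert\nu\Vert=1\}$, and for $\xi\in\CK_j$ the current $\eta_j+\xi$ fills and $\iota(\eta_j,\xi)>0$. For all but finitely many $\phi\in\Gamma$ the current $\xi_\phi=\phi^{-1}\sigma/|\phi|$ lies in some $\CK_j$, and we then put $\phi$ in $\Gamma_j$. The exceptions can be put anywhere, and we ignore them.

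Suppose that $\phi,\phi'\in\Gamma_j$ satisfy $\phi\eta_j=\phi'\eta_j$. Since $\Vert\phi\eta_j\Vert=|\phi|\,\iota(\eta_j,\xi_\phi)$, the ratio $r=|\phi'|/|\phi|$ is bounded above and below. Now $\phi'^{-1}\phi$ maps $\eta_j+\xi_\phi$ to $\eta_j+r\xi_{\phi'}$. By Lemma \ref{proper} it belongs to a fixed finite set.
\end{proof}

Under the assumptions of Theorem \ref{counting}, Lemmas \ref{complete} and \ref{finitetoone} give
\begin{equation}\label{Nn}
c\cdot n(cL)\le N(L)\le n(CL).
\end{equation}

\section{}\label{sec4}

Horizontal and vertical laminations identify the space of non-zero marked quadratic differentials with the open set
$$\CQ=\{(\lambda,\nu)\in\ML\times\ML:\ \lambda+\nu\text{ fills}\}.$$
The area is $\iota(\lambda,\nu)$. The group $G=\SL_2\BR$ acts continuously on $\CQ$, commuting with $\Map(S)$, and $-\mathrm{Id}$ acts trivially. The matrix $a_t=\mathrm{diag}(e^t,e^{-t})$ acts by $a_t(\lambda,\nu)=(e^t\lambda,e^{-t}\nu)$. The measure $\FM_{\Thu}\otimes\FM_{\Thu}$ is the $G$-invariant Masur--Veech measure, and the differentials of bounded area have finite volume modulo $\Map(S)$. See \cite{GaM,M3,ABEM} for all this. The representation $L^2(\CQ/\Gamma)$ is a multiple of $L^2(\CQ^1/\Gamma)$, so $\Delta$ has the same spectrum and the same eigenvalues on both.

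For compactly supported functions $F,f$ on $\CQ$ and $\phi\in\Map(S)$ we consider
\begin{equation}\label{star}
\begin{split}
I_t(\phi,F,f)&=\int_\CQ F(\phi^{-1}a_tq)f(q)\,dq\\
&=e^{-ht}\iint F(\lambda,e^{-t}\phi^{-1}\nu)\,f(e^{-t}\phi\lambda,\nu)\,d\lambda\,d\nu.
\end{split}
\end{equation}
The second expression, where the integrals are with respect to $\FM_{\Thu}$, comes from a change of variables in the first coordinate.

\begin{lem}\label{shadow}
\begin{enumerate}
\item Let $B\subset\CQ$ be compact and let $t\ge0$. Then $I_t(\phi,1_B,1_B)\le Ce^{-ht}$, and if $a_tB$ meets $\phi B$ then $|\phi|\asymp e^t$. The constants only depend on $B$.
\item There is a compact set $B\subset\CQ$ such that $I_t(\phi,1_B,1_B)\ge ce^{-ht}$ whenever $t$ is large and $e^t\le|\phi|\le e^{t+1}$.
\end{enumerate}
\end{lem}
\begin{proof}
The first bound is immediate from \eqref{star}. If $a_t(\lambda,\nu)=\phi(\lambda',\nu')$ with both pairs in $B$, then Lemma \ref{proper} gives
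$$|\phi|\asymp\Vert\phi(\lambda'+\nu')\Vert=e^t\Vert\lambda\Vert+e^{-t}\Vert\nu\Vert\asymp e^t.$$

If (2) fails, there are a compact exhaustion $(B_k)$ of $\CQ$, times $t_k\to\infty$ and mapping classes with $e^{t_k}\le|\phi_k|\le e^{t_k+1}$ such that $e^{ht_k}I_{t_k}(\phi_k,1_{B_k},1_{B_k})\to0$. Write $A_k=e^{-t_k}\phi_k$ and $A_k^*=e^{-t_k}\phi_k^{-1}$. We can assume that $A_k\sigma$ and $A_k^*\sigma$ converge to non-zero laminations $\lambda_\infty$ and $\nu_\infty$. Choose generic laminations $\lambda_0,\nu_0$ with $\iota(\lambda_0,\nu_\infty)>0$ and $\iota(\nu_0,\lambda_\infty)>0$.

For $\lambda$ in a small compact neighborhood $U$ of $\lambda_0$ we have $\Vert A_k\lambda\Vert\to\iota(\lambda,\nu_\infty)\asymp1$ and $\iota(A_k\lambda,A_k\sigma)\to0$. So the sets $A_kU$ accumulate on a compact set $\CZ$ of non-zero laminations having zero intersection with $\lambda_\infty$. No multiple of $\nu_0$ is in $\CZ$, and hence $\CZ\times\{\nu_0\}\subset\CQ$. It follows that, for a small neighborhood $V$ of $\nu_0$ and all large $k$, the sets $A_kU\times V$ lie in a fixed compact subset of $\CQ$. After shrinking $U$ and $V$, the same holds by symmetry for $U\times A_k^*V$. Now \eqref{star} gives
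$$e^{ht_k}I_{t_k}(\phi_k,1_{B_k},1_{B_k})\ge\FM_{\Thu}(U)\FM_{\Thu}(V)$$
for large $k$, a contradiction.
\end{proof}

For $F,f\in C_c(\CQ)$ set
$$\langle F,f\rangle_t=\sum_{\phi\in\Gamma}I_t(\phi,F,f).$$
For real functions this is, up to a constant factor, the matrix coefficient of $a_t$ between their $\Gamma$-periodizations in $L^2(\CQ/\Gamma)$. Put $K=\SO_2$. Fix a $K$-invariant function $f_0\ge0$ in $C_c(\CQ)$ which is at least $1$ on the set in Lemma \ref{shadow}(2), and let $m(t)=\langle f_0,f_0\rangle_t$. For large $t$ the lemma gives
\begin{align}
\vert\{\phi\in\Gamma:\ e^t\le|\phi|\le e^{t+1}\}\vert&\le Ce^{ht}m(t),\label{lower}\\
\vert\langle F,f\rangle_t\vert&\le C\Vert F\Vert_\infty\Vert f\Vert_\infty\,e^{-ht}n(Ce^t),\label{upper}
\end{align}
where in \eqref{upper} the constant depends on the supports.

We now recall some standard harmonic analysis \cite{He}. If $F$ and $f$ are real and $K$-invariant, then
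\begin{equation}\label{spherical}
\langle F,f\rangle_t=\int\varphi_\Lambda(t)\,d\omega_{F,f}(\Lambda),
\end{equation}
where $\omega_{F,f}$ is the spectral measure of $\Delta$ and $\varphi_\Lambda$ is the spherical function with eigenvalue $\Lambda$. For $\Lambda=\frac14(1-s^2)$ with $s\in[0,1]$ we have
$$\varphi_\Lambda(t)=\frac1{2\pi}\int_0^{2\pi}\left(e^{2t}\cos^2\theta+e^{-2t}\sin^2\theta\right)^{\frac{s-1}2}d\theta,$$
and $|\varphi_{\Lambda'}|\le\varphi_\Lambda$ for all $\Lambda'\ge\Lambda$. In particular $\varphi_{1/4}(t)\le C(1+t)e^{-t}$. Moreover, for a positive continuous function $\mathfrak c$ we have
\begin{equation}\label{asymptotic}
\varphi_\Lambda(t)\sim\mathfrak c(s)e^{(s-1)t}\quad\text{as }t\to\infty,
\end{equation}
uniformly for $s$ in compact subsets of $(0,1]$.

\begin{proof}[Proof of Theorem \ref{spectral}]
Let $f\in C_c(\CQ)$ be real and $K$-invariant. Define $s(f)\in[0,1]$ by requiring that $\frac14(1-s(f)^2)$ be the minimum of $\frac14$ and the bottom of the support of $\omega_{f,f}$. By \eqref{spherical} and \eqref{asymptotic} we have $\langle f,f\rangle_t\le e^{(s(f)-1+o(1))t}$, with equality if $s(f)>0$. So \eqref{lower} gives $\delta\le h-1+s(f_0)$, while \eqref{upper} gives $\delta\ge h-1+s(f)$ whenever $s(f)>0$. The periodizations of the functions $f$ span a dense subspace of the $K$-invariant vectors. Hence the supremum of $s(f)$ is $\sqrt{1-4\Lambda_0}$ if $\Lambda_0<\frac14$, and is $0$ otherwise. The theorem follows.
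\end{proof}

The proof also shows that if $\delta>h-1$, then $\Lambda_0$ is in the support of $\omega_{f_0,f_0}$.

\section{}\label{sec5}

In this section and the next two we assume that $\delta>h-1$. We set $\kappa=h-\delta\in[0,1)$ and $D(t)=e^{ht}m(t)$.

\begin{lem}\label{Kinvariant}
We have $D(t+r)/D(t)\to e^{\delta r}$ for all $r$, and $n(e^t)\asymp D(t)$ for large $t$. The function $e^{-\delta t}D(t)$ has a finite limit, which is positive if and only if $\Lambda_0$ is an eigenvalue. If $F,f\in C_c(\CQ)$ are $K$-invariant, then $e^{\kappa t}\langle F,f\rangle_t$ converges and
\begin{equation}\label{ratio}
\langle F,f\rangle_{t+r}=e^{-\kappa r}\langle F,f\rangle_t+o(m(t)).
\end{equation}
\end{lem}
\begin{proof}
We can assume that $F$ and $f$ are real. Since $m(t)=e^{(-\kappa+o(1))t}$, for every $\epsilon>0$ the range $\Lambda>\Lambda_0+\epsilon$ contributes $o(m(t))$ to \eqref{spherical}. In the remaining range, for fixed $r$ and small $\epsilon$, \eqref{asymptotic} gives
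$$\varphi_\Lambda(t+r)=(e^{-\kappa r}+O(\epsilon)+o(1))\varphi_\Lambda(t).$$
For $F=f=f_0$ this proves the first claim. Summing \eqref{lower} then gives $n(e^t)\le CD(t)$, and \eqref{upper} gives the reverse inequality. We can thus rewrite \eqref{upper} as
\begin{equation}\label{harnack}
\vert\langle F,f\rangle_t\vert\le C\Vert F\Vert_\infty\Vert f\Vert_\infty\,m(t),
\end{equation}
which holds for all $F,f\in C_c(\CQ)$. Since $2|\omega_{F,f}|\le\omega_{F,F}+\omega_{f,f}$, the integral of $\varphi_\Lambda(t)$ against $|\omega_{F,f}|$ over $[\Lambda_0,\Lambda_0+\epsilon]$ is at most $Cm(t)$, with $C$ independent of $\epsilon$. This proves \eqref{ratio}.

By dominated convergence, $e^{\kappa t}\langle F,f\rangle_t$ tends to $\mathfrak c(1-\kappa)\,\omega_{F,f}(\{\Lambda_0\})$. If $\Lambda_0$ is not an eigenvalue, these limits all vanish. If it is one, then by density the limit is positive for some $F=f$, and by \eqref{harnack} also for $f_0$.
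\end{proof}

We need to remove the assumption that the functions are $K$-invariant. The tool is a version of the injectivity of the Poisson transform.

\begin{lem}\label{poisson}
Let $\tau$ be a continuous linear functional on $C_c(\CQ)$ which is invariant under the upper or the lower unipotent subgroup of $G$. Suppose that there is $b\in(-2,2)$ such that, for each $F$, the function $T_F(r)=\tau(F\circ a_r)$ is $O(e^{br})$ on all of $\BR$. If $T_F=0$ for all $K$-invariant $F$, then $\tau=0$.
\end{lem}
\begin{proof}
By convolution and Fej\'er summation, it suffices to prove that $T_F=0$ when $F$ is smooth along $G$-orbits and has pure $K$-type. Let $H,E,E^-$ be the standard basis of the Lie algebra, acting by derivations. Then $W=E-E^-$ generates $K$, and $WF=ikF$ for an even integer $k$. We argue by induction on $|k|$, the case $k=0$ being the hypothesis.

We have $T_{HF}=T_F'$. Since $a_r$ normalizes both unipotent subgroups, we also have $T_{EF}=0$ or $T_{E^-F}=0$. For one of the two operators $Z=H\pm i(E+E^-)$, the $K$-type of $ZF$ has absolute value $|k|-2$. Using $E+E^-=2E-W=2E^-+W$ we get
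$$0=T_{ZF}=T_F'\pm kT_F.$$
So $T_F$ is a multiple of $e^{\mp kr}$. As $|k|\ge2$, the growth bound forces $T_F=0$.
\end{proof}

Say that a function $\Sigma(t)$ is {\em regular} if the quotient $y=\Sigma/D$ has the following properties:
\begin{itemize}
\item it is bounded for large $t$,
\item $y(t+r)-y(t)\to0$ as $t\to\infty$ for every $r$, and
\item if $\Lambda_0$ is an eigenvalue, then $y(t)$ converges.
\end{itemize}
Regular functions form a vector space, which is closed for the seminorm $\limsup|\Sigma|/D$.

\begin{prop}\label{regular}
The function $e^{ht}\langle F,f\rangle_t$ is regular for all $F,f\in C_c(\CQ)$.
\end{prop}
\begin{proof}
By \eqref{harnack}, every sequence $t\to\infty$ has a subsequence along which
$$M(F,f)=\lim\frac{\langle F,f\rangle_t}{m(t)}$$
exists for all $F$ and $f$. The form $M$ is positive on non-negative functions and satisfies $M(F\circ a_r,f)=M(F,f\circ a_{-r})$.

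If $u$ is upper unipotent, then $u_t=a_{-t}ua_t$ tends to the identity and $\langle F\circ u,f\rangle_t=\langle F,f\circ u_t^{-1}\rangle_t$. By \eqref{harnack}, $M$ is therefore invariant under the upper unipotent group in the first variable. Likewise it is invariant under the lower one in the second variable.

By \eqref{ratio}, the identity
\begin{equation}\label{scaling}
M(F\circ a_r,f)=e^{-\kappa r}M(F,f)
\end{equation}
holds for $K$-invariant $F$ and $f$. Any function is dominated by a $K$-invariant one, so $M(F\circ a_r,f)=O(e^{-\kappa r})$ on $\BR$ for all $F$ and $f$.

Now consider two forms with these invariance and growth properties, both satisfying \eqref{scaling} on $K$-invariant pairs and agreeing on such pairs. Applying Lemma \ref{poisson} to their difference, first in $F$ with $f$ being $K$-invariant and then in $f$, we see that they are equal. For the two sides of \eqref{scaling} with $r$ fixed, this proves \eqref{scaling} for all $F$ and $f$. That is the second condition in the definition of regularity. If $\Lambda_0$ is an eigenvalue, then by Lemma \ref{Kinvariant} any two limits $M$ agree on $K$-invariant pairs, and hence everywhere. That is the third condition.
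\end{proof}

\section{}\label{sec6}

To pass from correlations to curves, we need to know that most mapping classes squeeze all currents towards a single ray.

\begin{lem}\label{rankone}
Let $\CK$ be a compact subset of moduli space and $\theta>0$. Suppose that $|\phi_k|\to\infty$ and that each Teichm\"uller segment $[o,\phi_ko]$ spends at least a fraction $\theta$ of its length over $\CK$. If $\phi_k\xi/|\phi_k|\to\lambda$ and $\phi_k\xi'/|\phi_k|\to\lambda'$ for two currents $\xi,\xi'$, then $\lambda$ and $\lambda'$ lie on a common ray in $\ML$.
\end{lem}
\begin{proof}
Let $R_k$ be the length of the segment and $\chi_k$ the indicator function of the times spent over $\CK$. Choose $s_k\in[0,R_k]$ maximizing $\int_s^{R_k}(\chi_k-\frac\theta2)$. Then $R_k-s_k\to\infty$, and every subsegment starting at time $s_k$ spends at least a fraction $\frac\theta2$ of its length over $\CK$. In particular, the point at time $s_k$ is at bounded distance from an orbit point $\psi_ko$. Write $\phi_k=\psi_k\psi_k'$. By \eqref{kerckhoff} we have $|\psi_k||\psi_k'|\asymp|\phi_k|$.

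Translate the part of the segment after time $s_k$ by $\psi_k^{-1}$. Up to a subsequence, the translates converge to a ray which returns to $\CK$ at arbitrarily large times. By Masur's criterion \cite{Ma2}, the lamination $\nu$ contracted along this ray is generic. The laminations $\nu_k\to\nu$ contracted along the translates satisfy $\Vert\psi_k'^{-1}\nu_k\Vert\to0$, so that $\iota(\psi_k'\xi,\nu_k)\to0$. Up to a further subsequence we thus have $\psi_k'\xi/|\psi_k'|\to b\nu$ and $\psi_k'\xi'/|\psi_k'|\to b'\nu$ with $b,b'\ge0$.

For a simple curve $\alpha$, let $\alpha_\infty$ be an accumulation point of the bounded sequence $\frac{|\psi_k'|}{|\phi_k|}\psi_k^{-1}\alpha$. Then $\iota(\lambda,\alpha)=b\,\iota(\nu,\alpha_\infty)$ and $\iota(\lambda',\alpha)=b'\iota(\nu,\alpha_\infty)$. Hence $b'\lambda=b\lambda'$, and both laminations vanish if $b=b'=0$.
\end{proof}

We will use the following case of a theorem of Eskin, Mirzakhani and Rafi \cite[Theorem 1.7]{EMR}. For every $\epsilon>0$ there are $\CK$ and $\theta$ such that, among the $\phi\in\Map(S)$ with $d(o,\phi o)\le R$, at most $O(e^{(h-1+\epsilon)R})$ have a segment $[o,\phi o]$ spending less than a fraction $\theta$ of its length over $\CK$. We fix $\epsilon<\delta-(h-1)$ and call these mapping classes {\em exceptional}. Only $o(D(t))$ of them have $|\phi|\le Ce^t$.

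\begin{prop}\label{curves}
With the assumptions of Theorem \ref{counting}, the function
$$\Sigma(t)=\sum_{\gamma\in\Gamma\gamma_0}f(e^{-t}\gamma)$$
is regular for every $f\in C_c(\CC\setminus\{0\})$.
\end{prop}
\begin{proof}
Using a partition of unity, we can assume that there is a generic lamination $\nu_0$ such that $\iota(\cdot,\nu_0)>0$ on the support of $f$. We proceed in three steps.
\medskip

\noindent{\em Step 1.} Let $\lambda_0$ be generic, and let $\Psi$ be a continuous function with compact support in $\{(\lambda,\nu)\in\ML^2:\ \iota(\lambda,\nu_0)>0,\ \iota(\lambda_0,\nu)>0\}$. We claim that
$$\Sigma_\Psi(t)=\sum_{\phi\in\Gamma}\Psi(e^{-t}\phi\lambda_0,e^{-t}\phi^{-1}\nu_0)$$
is regular.

By Lemma \ref{shadow}(1), only mapping classes with $|\phi|\asymp e^t$ contribute, and there are $O(D(t))$ of those. By uniform approximation we can thus assume that $\Psi(\lambda,\nu)=f_1(\lambda)F_2(\nu)$. Let $F_1,f_2\ge0$ be continuous functions of integral one, supported in small neighborhoods of $\lambda_0$ and $\nu_0$ respectively. Then $F_1\otimes F_2$ and $f_1\otimes f_2$ belong to $C_c(\CQ)$, and \eqref{star} gives
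$$e^{ht}\langle F_1\otimes F_2,f_1\otimes f_2\rangle_t=\sum_{\phi\in\Gamma}\iint\Psi(e^{-t}\phi\lambda,e^{-t}\phi^{-1}\nu)F_1(\lambda)f_2(\nu)\,d\lambda\,d\nu.$$
The maps $e^{-t}\phi^{\pm1}$ with $|\phi|\le Ce^t$ are locally bounded and equicontinuous on $\ML$. Indeed, $\iota(e^{-t}\phi\lambda,\alpha)=\iota(\lambda,e^{-t}\phi^{-1}\alpha)$ and the last argument stays in a compact set. So, if the neighborhoods are small, the sum differs from $\Sigma_\Psi(t)$ by an arbitrarily small multiple of $D(t)$. The claim follows from Proposition \ref{regular}.
\medskip

\noindent{\em Step 2.} Let $\Omega$ be the open set of those $\nu\in\ML\setminus\{0\}$ for which $\gamma_0+\nu$ fills. Note that $\iota(\gamma_0,\nu)>0$ on $\Omega$. We claim that
$$\Sigma^F(t)=\sum_{\phi\in\Gamma}f(e^{-t}\phi\gamma_0)F(e^{-t}\phi^{-1}\nu_0)$$
is regular for every $F\in C_c(\Omega)$.

We can assume that $\iota(\lambda_0,\cdot)>0$ on the support of $F$ for some generic $\lambda_0$. Set
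$$r(\nu)=\frac{\iota(\gamma_0,\nu)}{\iota(\lambda_0,\nu)}\qquad\text{and}\qquad\Psi(\lambda,\nu)=f(r(\nu)\lambda)F(\nu).$$
If $\phi$ contributes to $\Sigma^F(t)$ or to $\Sigma_\Psi(t)$, then $\nu=e^{-t}\phi^{-1}\nu_0$ is in the support of $F$, and $|\phi|\asymp e^t$ by Lemma \ref{proper}. The currents $e^{-t}\phi\gamma_0$ and $r(\nu)e^{-t}\phi\lambda_0$ have the same intersection number with $\nu_0$, and this number is bounded below. By Lemma \ref{rankone}, they become uniformly close as $t\to\infty$ provided that $\phi$ is not exceptional. Hence $\Sigma^F-\Sigma_\Psi=o(D)$, and the claim follows from Step 1.
\medskip

\noindent{\em Step 3.} It remains to approximate $\Sigma$ by functions $\Sigma^F$. For each $\gamma$ with $f(e^{-t}\gamma)\neq0$, Lemma \ref{complete} gives $\phi_\gamma\in\Gamma$ with $\phi_\gamma\gamma_0=\gamma$ and $|\phi_\gamma|\le Ce^t$. The lamination $\nu_\gamma=e^{-t}\phi_\gamma^{-1}\nu_0$ belongs to a fixed compact set $\CZ\subset\ML\setminus\{0\}$.

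If $\nu\in\CZ\setminus\Omega$, then some minimal measured lamination crosses neither $\gamma_0$ nor $\nu$. Either it is a simple curve, or it fills a proper subsurface whose boundary crosses neither of them. Therefore, for every integer $k\ge1$, the open set
$$O=\left\{\nu:\ \Vert\alpha\Vert\,\iota(\alpha,\nu)<\tfrac1k\text{ for some simple curve }\alpha\text{ with }\iota(\alpha,\gamma_0)=0\right\}$$
contains $\CZ\setminus\Omega$. This means that $\CZ\setminus O$ is a compact subset of $\Omega$.

By Lemma \ref{proper}, the group $\Gamma_0=\Gamma\cap\Stab(\gamma_0)$ acts properly discontinuously on $\Omega$. So there is $F\ge0$ in $C_c(\Omega)$ such that $\sum_{\psi\in\Gamma_0}F\circ\psi$ is at most $1$ everywhere and equals $1$ on $\CZ\setminus O$. Grouping the terms of $\Sigma^F$ into cosets of $\Gamma_0$ we get
$$|\Sigma(t)-\Sigma^F(t)|\le\Vert f\Vert_\infty\cdot\vert\{\gamma:\ f(e^{-t}\gamma)\neq0,\ \nu_\gamma\in O\}\vert.$$

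Take $\gamma$ in this set and $\alpha$ as in the definition of $O$. The current $e^{-t}\gamma+\nu_0$ stays in a compact set of filling currents, and $\iota(\phi_\gamma\alpha,\gamma)=0$. Lemma \ref{proper} thus gives
$$\Vert\phi_\gamma\alpha\Vert\le C\iota(\phi_\gamma\alpha,\nu_0)=Ce^t\iota(\alpha,\nu_\gamma)\le\frac{Ce^t}{k\Vert\alpha\Vert}.$$
There is $p\ge1$, independent of $\alpha$, with $T_\alpha^p\in\Gamma_0$. The $k$ elements $\phi_\gamma T_\alpha^{pj}\in\Gamma$ with $1\le j\le k$ map $\gamma_0$ to $\gamma$, and by \eqref{twist} they have size at most $Ce^t$. There are hence at most $n(Ce^t)/k\le CD(t)/k$ such geodesics $\gamma$. As $C$ does not depend on $k$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counting}]
By \eqref{Nn} and Lemma \ref{Kinvariant} we have $N(e^t)\asymp D(t)$. Consider the measures
$$\mu_t=\frac1{D(t)}\sum_{\gamma\in\Gamma\gamma_0}\delta_{e^{-t}\gamma}$$
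on $\CC$. For every $r>0$ they satisfy $\mu_t(\{\ell_S\le r\})\asymp r^\delta$ when $t$ is large, with constants independent of $r$. So every sequence $t_k\to\infty$ has a subsequence along which $\mu_{t_k}$ converges to a non-zero Radon measure $\mu$ without atom at $0$. This measure is $\Gamma$-invariant. It is supported by $\ML$, because all $\gamma\in\Gamma\gamma_0$ have the same self-intersection number.

By Proposition \ref{curves}, the measures $\mu_{t_k+r}$ also converge to $\mu$ for every $r$. Since $D(t+r)/D(t)\to e^{\delta r}$, this says that $\mu$ is homogeneous of degree $\delta$. In particular the level sets of $\ell_S$ have measure zero, and
$$\frac{N(re^{t_k})}{D(t_k)}\longrightarrow r^\delta\mu(\{\ell_S\le1\})>0.$$
The sequence was arbitrary, so $N(rL)/N(L)\to r^\delta$.

If $\Lambda_0$ is an eigenvalue, then $\mu_t$ converges by Proposition \ref{curves}, and $e^{-\delta t}D(t)$ has a positive limit. Hence so does $N(L)/L^\delta$. Otherwise $e^{-\delta t}D(t)\to0$ and $N(L)=o(L^\delta)$.
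\end{proof}

\section{}\label{sec7}

The main point in Theorem \ref{distribution} is singularity. The following argument is modeled on Sarig's work on horocycle flows on regular covers \cite{Sa}.

\begin{lem}\label{singular}
Let $\Gamma'$ be an infinite normal subgroup of $\Map(S)$. A $\Gamma'$-invariant Radon measure on $\ML$ which is homogeneous of degree $\delta<h$ is singular with respect to $\FM_{\Thu}$.
\end{lem}
\begin{proof}
The density of the absolutely continuous part can be chosen to be a $\Gamma'$-invariant function $u$ with $u(r\lambda)=r^{\delta-h}u(\lambda)$. Suppose that $u>0$ on a set of positive measure.

The group $\Gamma'$ contains a pseudo-Anosov map $\psi$ \cite{Iv}, and $\iota(\psi^k\lambda,\nu)\to\infty$ for almost every pair $(\lambda,\nu)$. So there are a power $T$ of $\psi$ and a compact set $B\subset\CQ$ of positive volume such that, for all $(\lambda,\nu)\in B$,
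$$\lambda\text{ is generic},\qquad u(\lambda)>0,\qquad\iota(T\lambda,\nu)\ge2\iota(\lambda,\nu).$$
Then $B'=\{(T\lambda,\nu):(\lambda,\nu)\in B\}$ is also a compact subset of $\CQ$. By recurrence in $\CQ/\Map(S)$, there are times $t_k\to\infty$ for which the sets $B_k=\{q\in B:\ a_{t_k}q\in\Map(S)B\}$ have volume bounded below.

For $q=(\lambda,\nu)\in B_k$, choose $\phi$ measurably so that $(\lambda',\nu')=\phi^{-1}a_{t_k}q$ lies in $B$, and put
$$\lambda^*=\phi T\phi^{-1}\lambda=e^{-t_k}\phi T\lambda'.$$
By normality we have $u(\lambda^*)=u(\lambda)$. By Lemma \ref{shadow}(1) we have $\Vert\lambda^*\Vert\le C$. Moreover,
$$\iota(\lambda^*,\lambda)=e^{-2t_k}\iota(T\lambda',\lambda')\qquad\text{and}\qquad\iota(\lambda^*,\nu)=\iota(T\lambda',\nu')\ge2\iota(\lambda,\nu).$$
On the part of $B_k$ corresponding to a given $\phi$, the map $(\lambda,\nu)\mapsto(\lambda^*,\nu)$ is injective and volume preserving, with image in $a_{-t_k}\phi B'$. The translates of $B'$ have bounded overlap. So the map is boundedly finite-to-one on $B_k$, uniformly in $k$.

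By Lusin's theorem, $u$ is continuous on a compact set $\CK\subset\{\Vert\cdot\Vert\le C\}$ whose complement in this ball has measure as small as we wish. We can thus find $(\lambda_k,\nu_k)\in B_k$ with $\lambda_k,\lambda_k^*\in\CK$. Passing to a limit we get $(\lambda,\nu)\in B$ and $\lambda^*\in\ML$ with
$$u(\lambda^*)=u(\lambda)>0,\qquad\iota(\lambda^*,\lambda)=0,\qquad\iota(\lambda^*,\nu)\ge2\iota(\lambda,\nu).$$
Since $\lambda$ is generic, $\lambda^*=r\lambda$ with $r\ge2$. This contradicts the homogeneity of $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{distribution}]
Write $L=e^t$ and pass to a subsequence along which the measures $\mu_t$ converge. This is unnecessary if $\Lambda_0$ is an eigenvalue. Let $\mu$ be the limit, rescaled so that $\mu(\{\ell_S\le1\})=1$. As in \cite{ES}, we have
$$\frac{m_L}{L\cdot N(L)}=\frac{D(t)}{N(L)}\int_{\{\ell_S\le1\}}\overline\xi\,d\mu_t(\xi)\longrightarrow\int_{\{\ell_S\le1\}}\overline\lambda\,d\mu(\lambda).$$
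The total mass of the limit is $\int_{\{\ell_S\le1\}}\ell_S\,d\mu=\frac\delta{\delta+1}$. This proves the first two claims.

Under the assumptions of the last one, Lemma \ref{singular} and homogeneity give a Borel cone $E$ of generic laminations which has full Thurston measure and satisfies $\mu(E)=0$. The set $\mathcal E\subset T^1S$ of vectors tangent to the supports of the laminations in $E$ is analytic, hence measurable, and it has full $\FM^S$-measure. Every leaf of a generic lamination is dense in its support. So a measured lamination whose support shares a leaf with some $\lambda\in E$ does not cross $\lambda$, and is therefore in $E$. It follows that $\overline\lambda(\mathcal E)=0$ for $\mu$-almost every $\lambda$.
\end{proof}

\section{}\label{sec8}

The first part of Theorem \ref{gap} is the analogue of Beardon's bound $\frac12$ for Fuchsian groups with parabolic elements \cite{Be}. Our argument is a discrete version of that of Dal'bo, Otal and Peign\'e \cite{DOP}. For a set $A$ of mapping classes we write $P_A(s)=\sum_{\phi\in A}|\phi|^{-s}$.

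\begin{proof}[Proof of Theorem \ref{gap}]
Let $\Gamma_0=\Gamma\cap\Stab(\alpha)$. Every simple curve other than $\alpha$ has infinite $\Gamma_0$-orbit, so $\Gamma$ does not virtually fix a curve. It also contains $\BZ^2$, and hence it is non-elementary.

Apply Lemma \ref{finitetoone} to $\gamma_0=\alpha$. The stabilizer $H_j$ of $\eta_j$ in $\Gamma$ is conjugate to $\Gamma_0$, and the multiplication $\Gamma_j\times H_j\to\Gamma$ is boundedly finite-to-one. Therefore $P_{\Gamma_j}(s)P_{\Gamma_0}(s)\le CP_\Gamma(s)$ for $s\in(\delta,\delta+1]$, with $C$ independent of $s$. Summing over $j$ and dividing by $P_\Gamma(s)<\infty$ we get $P_{\Gamma_0}(s)\le C$. Hence $P_{\Gamma_0}(\delta)<\infty$. On the other hand, $P_{\Gamma_0}(h-1)=\infty$ by Lemma \ref{stabilizer}. So $\delta>h-1$.
\medskip

We now construct the examples. Let $\Gamma_0$ be a torsion free subgroup of finite index in $\Stab(\alpha)$, and let $\psi$ be a pseudo-Anosov map with invariant laminations $\lambda^\pm$. We claim that the two rays $\BR_{>0}\lambda^\pm$ have a conical neighborhood $U\subset\CC\setminus\{0\}$ such that
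\begin{equation}\label{pingpong}
\iota(\tau\xi,\xi')\ge c\,|\tau|\,\Vert\xi\Vert\,\Vert\xi'\Vert\quad\text{for all }\tau\in\Gamma_0\setminus\{1\}\text{ and }\xi,\xi'\in U.
\end{equation}
Indeed, let $\CZ$ be the compact set of laminations of norm one which do not cross $\alpha$. For small $U$ we have $\iota(\xi,\lambda)\ge c\Vert\xi\Vert$ for all $\xi\in U$ and $\lambda\in\CZ$. As $|\tau|\to\infty$, the currents $\tau^{-1}\sigma/|\tau|$ accumulate on $\CZ$. Thus $\Vert\tau\xi\Vert\asymp|\tau|\Vert\xi\Vert$, and $\tau\xi/\Vert\tau\xi\Vert$ also accumulates on $\CZ$, uniformly in $\xi\in U$. This proves \eqref{pingpong} for all but finitely many $\tau$. A mapping class which sends one of the two rays to one of them is pseudo-Anosov or has finite order, so we can treat the remaining $\tau$ by shrinking $U$.

By \eqref{pingpong}, the currents $\xi$ in $\Gamma_0\sigma$, or in $\tau U$ with $\tau\in\Gamma_0\setminus\{1\}$, satisfy $\iota(\xi,\lambda^\pm)\ge c\Vert\xi\Vert$. So, if $p$ is large, every $\psi^k$ with $k\in p\BZ\setminus\{0\}$ maps them into $U$. Let $W_m$ be the set of words
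$$\psi^{k_1}\tau_1\cdots\psi^{k_m}\tau_m\quad\text{with }k_i\in p\BZ\setminus\{0\}\text{ and }\tau_i\in\Gamma_0\setminus\{1\}.$$
For such a word $\phi$ we have $\phi\sigma\in U$ and $\phi^{-1}\sigma\in\tau_m^{-1}U$. For any two words, \eqref{pingpong} then gives
$$|\phi\phi'|=\iota(\phi'\sigma,\phi^{-1}\sigma)\ge c|\phi||\phi'|,$$
and similarly $|\psi^k\tau|\ge c|\psi^k||\tau|$. Here $c$ is independent of $p$.

For large $p$, the group $\Gamma=\langle\Gamma_0,\psi^p\rangle$ is therefore a free product. Each of its elements becomes a word after multiplying on either side by at most one fixed element, so $P_\Gamma(s)\asymp\sum_mP_{W_m}(s)$. For $s>h-1$, Lemma \ref{stabilizer} shows that $P_{W_1}(s)$ is finite and tends to $0$ as $p\to\infty$. Since
$$P_{W_{m+m'}}(s)\le CP_{W_m}(s)P_{W_{m'}}(s),$$
we conclude that $\delta(\Gamma)\to h-1$ as $p\to\infty$.

Finally, fix $p$. The last inequality shows that $\pi(s)=\lim\frac1m\log P_{W_m}(s)$ exists and that $P_{W_m}(s)\ge ce^{m\pi(s)}$ for $s$ near $\delta$. The function $\pi$ is convex and finite on $(h-1,\infty)$. It is non-negative on $(h-1,\delta)$, where $P_\Gamma$ diverges. Hence $\pi(s)\ge-C(s-\delta)$, and $P_\Gamma(s)\ge c/(s-\delta)$, for $s$ slightly larger than $\delta$. This rules out $n(L)=o(L^\delta)$. By Lemma \ref{Kinvariant}, $\Lambda_0$ is an eigenvalue.
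\end{proof}

\section{}\label{sec9}

It remains to treat homology classes. The group $\Gamma_x$ does not change if we replace $x$ by the primitive class of which it is a multiple, so we assume that $x$ is primitive. We will use that the $G$-action on $\CQ^1/\Map(S)$ is ergodic and has a spectral gap \cite{AR,AG}. The computation below is a form of Forni's variational formulas for the Hodge norm \cite{F}.

\begin{lem}\label{hodge}
We have $\Lambda_0(\Gamma_x)>0$.
\end{lem}
\begin{proof}
Choose a symplectic basis of homology whose first element is $x$, and let $Y$ be the imaginary part of the period matrix. Then $(Y^{-1})_{11}$ is the squared norm of the functional $\int_x$ on holomorphic $1$-forms. So $\rho=\log(Y^{-1})_{11}$ defines a $K$-invariant function on $\CQ^1/\Gamma_x$.

On a Teichm\"uller disk the period matrix is holomorphic, and hence $\partial\bar\partial Y=0$. Let $A=Y^{-1/2}(\partial Y)Y^{-1/2}$, and let $w$ be the unit vector in the direction of $Y^{-1/2}e_1$. Differentiating, we get
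$$\partial\rho=-w^tAw\qquad\text{and}\qquad\partial\bar\partial\rho=2|Aw|^2-|w^tAw|^2\ge|Aw|^2\ge|\partial\rho|^2.$$
By Rauch's formula, $A$ is a constant multiple of the matrix $(\int\beta\,\omega_i\omega_j)$. Here $(\omega_i)$ is an orthonormal basis of holomorphic $1$-forms and $\beta$ is the Beltrami differential tangent to the disk. Denoting by $\nabla$ the gradient along the disks, we obtain
$$-\Delta\rho\ge|\nabla\rho|^2\qquad\text{and}\qquad-\Delta\rho\ge b,$$
where $b$ is a constant times the square of the smallest singular value of this matrix. Thus $b\ge0$ is a continuous function on $\CQ^1/\Map(S)$. It does not vanish identically. Indeed, the matrix is invertible for a suitable Beltrami differential concentrated near $g$ general points, and every tangent vector to Teichm\"uller space is tangent to a Teichm\"uller disk.

Let $F$ be a real, $K$-invariant, compactly supported function on $\CQ^1/\Gamma_x$ which is smooth along the orbits. Integrating by parts we get
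$$\int F^2(-\Delta\rho)=-2\int F\,\nabla F\cdot\nabla\rho\le2\Vert\nabla F\Vert_2\left(\int F^2(-\Delta\rho)\right)^{1/2}.$$
Therefore $\int bF^2\le4\Vert\nabla F\Vert_2^2$.

Suppose that $\Lambda_0=0$. Then there are almost $G$-invariant unit vectors which are $K$-invariant. After truncating them and convolving with a fixed smooth bi-$K$-invariant probability density, we get almost invariant functions $F_k$ as above with $\Vert F_k\Vert_2=1$ and $\Vert\nabla F_k\Vert_2\to0$. Let $\bar F_k$ be the function on $\CQ^1/\Map(S)$ given by the $\ell^2$-norm of $F_k$ on each fiber. The $\bar F_k$ are again almost invariant unit vectors. By the spectral gap they converge in $L^2$ to a positive constant. This contradicts $\int b\bar F_k^2\le4\Vert\nabla F_k\Vert_2^2\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{homology}]
The geodesic $\phi\gamma_0$ has the same class as $\gamma_0$, up to sign, if and only if $\phi\in\Gamma_x$. This proves the first claim and shows that $\Stab(\gamma_0)\subset\Gamma_x$. The groups $\Gamma_x$ are all conjugate, so they have the same exponent $\delta_g$.

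The group $\Gamma_x$ contains the stabilizer of a simple closed geodesic $\alpha$ in the primitive class $x$. It also contains the Torelli group, which is infinite and normal, and hence does not fix $\alpha$. So $\delta_g>6g-7$ by Theorem \ref{gap}, and $\delta_g<6g-6$ by Lemma \ref{hodge} and Theorem \ref{spectral}. Theorems \ref{counting} and \ref{distribution} now give the remaining claims.
\end{proof}

\end{document}
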